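# Random metrics from multiplicative cascades: the scaling limit in the subcritical phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Attach independent, identically distributed positive weights to the dyadic subcubes of $[0,1]^d$, $d\ge2$. Let $D_n$ be the length metric whose density is the product of the weights of the first $n$ generations. We prove that throughout the subcritical phase, $D_n$, suitably normalized, converges in probability to a geodesic metric that is bi-Hölder equivalent to the Euclidean one. The law of the weights is only required to have all positive and negative moments, so it may be lognormal or take two values. Apart from the critical case, the condition for convergence is sharp.

## 1. Introduction

We study first-passage percolation on a Mandelbrot cascade. Fix $d\ge2$ and a positive random variable $W$ with $\mathbf EW^s<\infty$ for all real $s$. Give each closed dyadic cube $Q\subset\mathbf R^d$ of side $2^{-j}$, $j\ge1$, an independent copy $W_Q$ of $W$. For a dyadic cube $R$ of side $2^{-n}$, put $\rho_n(R)=\prod_{Q\supseteq R}W_Q$.

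An *$n$-path* $\pi$ is a polygonal line in which each segment $[z_{i-1},z_i]$ is labelled by a dyadic cube $R_i$ of side $2^{-n}$ that contains it. Its length is
$$\psi_n(\pi)=\sum_i\rho_n(R_i)\,|z_i-z_{i-1}|.$$
For $x,y\in S=[0,1]^d$, let $D_n(x,y)$ be the least length of an $n$-path from $x$ to $y$ with labels in $S$. This is the length metric with density $\rho_n$.

Two growth rates govern $D_n$. Let $\chi_n$ be the least length of an $n$-path in $\mathbf R^d$ that meets $S$ and has $\ell^\infty$-diameter at least $1/4$. Define
$$\lambda=\sup\{\nu>0:\mathbf P(\chi_n\ge\nu^n)\to1\},\qquad w_*=\inf_{p>0}\,(2^d\,\mathbf EW^p)^{1/p}.$$
The first is the growth rate of macroscopic distances. The second is that of $\max\rho_n$ over $S$. The cascade is *subcritical* if $w_*<2\lambda$, which says that the heaviest cube of side $2^{-n}$ is negligible on the macroscopic scale. Write $\mathbf 0$ and $\mathbf 1$ for opposite corners of $S$.

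**Theorem 1.1.** *If $w_*<2\lambda$, then $D_n/\mathbf ED_n(\mathbf 0,\mathbf 1)$ converges in probability, uniformly on $S\times S$, to a random geodesic metric. Almost surely, the identity map between this metric and the Euclidean metric is Hölder continuous in both directions. Moreover, $\lambda^{-n}\,\mathbf ED_n(\mathbf 0,\mathbf 1)$ stays between two positive constants.*

**Proposition 1.2.** *If $w_*>2\lambda$, then there are no constants $c_n$ for which $D_n/c_n$ converges in law, in the uniform topology, to a metric.*

*Remark 1.3.* Theorem 1.1 applies whenever $W$ takes values in an interval $[w,w']$ with $w'<2w$, because then $w_*\le w'$ and $\lambda\ge w$. For Gaussian branching random walk, $\log W\sim N(0,\xi^2\log2)$, we have $w_*=2^{\xi\sqrt{2d}}$. Writing $\lambda=2^{\xi\mathsf Q-1}$, the hypothesis becomes $\mathsf Q>\sqrt{2d}$, as in Liouville quantum gravity. A union bound on $\min\rho_n$ shows that it holds at least for $\xi<1/(2\sqrt{2d})$. We do not treat the case $w_*=2\lambda$, and we do not show that $\lambda^{-n}\mathbf ED_n(\mathbf 0,\mathbf 1)$ converges.

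### 1.1. Background and related results

The measures with density $\rho_n$, divided by their mean, form a martingale, and their limits were described by Kahane and Peyrière [13]. For $d=1$ a length metric is the same thing as a measure, and Benjamini and Schramm [3] proved a KPZ formula for it. For $d\ge2$ the minimization over paths destroys the martingale property. The problem of constructing a limiting metric is discussed by Benjamini [2] and motivates the work of Khristoforov, Kleptsyn and Triestino [14]. They solved it on hierarchical graphs, where the pieces meet in finitely many points and the distance satisfies a scalar recursion. On the square, Ding and Goswami [10] bounded the distance exponent for lognormal weights. We know of no earlier proof of tightness on the square or the cube.

Much more is known for stationary Gaussian analogues. Ding and Dunlap [9] obtained subsequential limits for the planar discrete free field at high temperature. For a continuum approximation, Ding, Dubédat, Dunlap and Falconet [8] proved tightness in the whole subcritical phase, and Gwynne and Miller [12] proved convergence. Ding, Gwynne and Zhuang [11] proved subcritical tightness in higher dimensions. Related recent work treats diffusions in weak log-correlated potentials [1] and random $p$-resistance forms on nested fractals [7].

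These results do not cover cascades. A cascade is not translation invariant, and its density jumps across dyadic hyperplanes by factors that are unbounded as $n\to\infty$. For general $W$ there is also no Cameron–Martin formula with which to perturb the density.

### 1.2. Proof approach and the Efron–Stein method

We start from the main idea of [9]. Without knowing the distance exponent, one bounds short crossings from below by a percolation argument and bounds diameters from above by gluing. An RSW-type comparison and a multiscale Efron–Stein estimate then close the gap between the two.

In [9] the RSW comparison feeds into the variance bound. We reverse this order. At certain "regular" scales the variance bound needs no lower bound on distances (Section 5). It yields a zero–one law, and the zero–one law yields the RSW comparison (Section 6). Events of the form "this crossing has negligible cost" do not depend on the first generations, so for them translation invariance is restored. As in [11], symmetries replace planarity.

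For uniqueness we follow the plan of Gwynne and Miller [12]. Two limits are bi-Lipschitz equivalent, and the optimal constants can be improved by forcing geodesics through shortcuts. Our use of independent concentric regions also comes from their work. The local modifications go back to van den Berg and Kesten [4]. The new estimate here is Proposition 7.3, which says that a geodesic spends little of its length in rare local environments, whatever the jumps of the density nearby.

## 2. Preliminaries

### 2.1. Notational conventions

**Cubes.** Let $\mathcal Q_j$ be the set of closed dyadic cubes of side $2^{-j}$, said to have *level* $j$. The level-$i$ ancestor of $Q$ is $Q^i$. The union of the $3^d$ cubes of the same level that touch $Q$ is $N(Q)$. A *chain* is a sequence of distinct cubes of one level in which consecutive cubes touch.

The weights *below* $Q$ are those of its proper dyadic subcubes. The weights of level at most $k$ generate the $\sigma$-field $\mathcal F_k$. For $R\in\mathcal Q_n$ put $\rho_{j,n}(R)=\rho_n(R)/\rho_j(R^j)$. Unless another metric is named, distances and diameters refer to the $\ell^\infty$ norm. A set of diameter less than $2^{-j}$ meets at most $2^d$ cubes of $\mathcal Q_j$, and any two of these touch.

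**Paths.** Segments may be subdivided freely. A path is *in* a union of cubes $U$ if its labels are contained in $U$. We write $\psi_n(\pi;U)$ for the length of the segments of $\pi$ labelled in $U$. Minimizing paths exist, since a label need not be repeated, and we choose them measurably.

For $Q\in\mathcal Q_j$ and $n\ge j$, let $\Delta_n(Q)$ be the diameter of $Q$ for the metric given by $n$-paths in $Q$. Put
$$H_n=\Delta_n(S),\qquad M_{n,j}=\max\{\Delta_n(Q):Q\in\mathcal Q_j,\ Q\subset S\}.$$
Then $\Delta_n(Q)$ equals $2^{-j}\rho_j(Q)$ times a copy of $H_{n-j}$ that is determined by the weights below $Q$. If $\pi$ is a shortest path in $U\supset Q$, then rerouting it between its first and last segments in $Q$ shows that
$$\psi_n(\pi;Q)\le\Delta_n(Q).\tag{2.1}$$

Let $\chi_n(Q)$ be $2^j$ times the least length, for the density $\rho_{j,n}$, of a path that meets $Q$ and has diameter at least $2^{-j}/4$. It has the law of $\chi_{n-j}$ and depends only on the weights below the cubes of $N(Q)$.

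**Constants.** Until Subsection 8.3 the cascade is subcritical. Fix $p>0$ and $\mu<\lambda$ with
$$\kappa:=2^d\,\mathbf EW^p/(2\mu)^p<1,\qquad\text{and put}\qquad a_n=\|H_n\|_p.$$
Necessarily $p>d\ge2$. Indeed, a straight path gives $\lambda^q\le2^{1-q}\mathbf EW^q$ for $q\le1$. This excludes $p\le1$. It also gives $\lambda\le\mathbf EW$, so that $\kappa>2^{d-p}$ when $p>1$. Constants $c,C$ depend only on $d,p,\mu$ and the law of $W$, unless otherwise indicated.

### 2.2. Coarse-graining a path

A path may enter a very heavy cube for a very short time, so we cannot charge it for every cube that it visits. Say that an $n$-path $\pi$ *uses* $Q\in\mathcal Q_j$ if
$$\psi_n(\pi;Q)\ge2^{-d-j}\rho_j(Q)\chi_n(Q).\tag{2.2}$$

**Lemma 2.1.** *Let $\pi$ be an $n$-path from $x$ to $y$ of diameter at least $2^{-j}/4$, where $j\le n$. There is a chain of level-$j$ cubes used by $\pi$ whose first cube touches every level-$j$ cube containing $x$, and whose last cube touches every level-$j$ cube containing $y$.*

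*Proof.* Cut $\pi$ into consecutive pieces of diameter $2^{-j}/4$ and a final piece of smaller diameter. Each full piece meets at most $2^d$ cubes of $\mathcal Q_j$. Select the one that carries the largest part of its $\rho_{j,n}$-length. This cube satisfies (2.2). Two consecutive pieces together have diameter less than $2^{-j}$, so the required cubes touch. Finally, erase loops. ∎

## 3. Regular scales

Call $n$ *$L$-regular* if $a_{n-j}\le L\mu^{-j}a_n$ for all $0\le j\le n$. The $1$-regular scales are the record times of the sequence $a_n\mu^{-n}$. Sections 4–6 prove that all scales are regular and that crossings are comparable to diameters.

**Theorem 3.1.** *For all $0\le j\le n$ and $s>0$,*
$$c\mu^ja_{n-j}\le a_n\le C^ja_{n-j},\qquad \mathbf E(a_n/\chi_n)^s\le C_s.$$

The bound $a_n\le C^ja_{n-j}$ is immediate, since $H_n$ is at most the sum of $\Delta_n(Q)$ over the $2^d$ children of $S$.

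## 4. Lower bounds on crossing quantiles

For a small $\varepsilon_0\in(0,1/2)$, fixed in the next proof, let $e_n=\sup\{t:\mathbf P(\chi_n<t)\le\varepsilon_0\}$. Then
$$\mathbf P(\chi_n<e_n)\le\varepsilon_0\le\mathbf P(\chi_n\le e_n).$$
Since $0<\chi_n\le H_n$, we have $0<e_n\le2a_n$.

**Lemma 4.1.** *For all $n,h\ge0$, outside an event of probability $C2^{dh}e^{-c2^h}$,*
$$\chi_{n+h}\ge c\,e_n\min\{\rho_h(R):R\in\mathcal Q_h,\ R\subset N(S)\}.$$

*Proof.* We may assume $h\ge6$. Put $K=2^{h-3}$, and call $R\in\mathcal Q_h$ bad if $\chi_{n+h}(R)<e_n$. Cubes whose indices agree modulo $3$ are bad independently. So the probability that some chain of $K$ cubes starting in $N(S)$ is at least half bad is at most
$$3^d2^{dh}\cdot3^{dK}\cdot2^K\varepsilon_0^{K/(2\cdot3^d)}.$$
Choose $\varepsilon_0$ so that this is at most $3^d2^{dh}2^{-K}$.

The path realizing $\chi_{n+h}$ is in $N(S)$ and contains two points at distance $1/4$. By Lemma 2.1 it uses a chain of $K$ cubes. Sum (2.2) over those that are not bad. ∎

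**Proposition 4.2.** *For every $\mu'<\lambda$ there is $k_0$ such that $e_{n+k}\ge(\mu')^ke_n$ for all $n\ge0$ and $k\ge k_0$.*

*Proof.* Fix $\nu\in(\mu',\lambda)$. Choose $\delta>0$ and then $\eta>0$ so small that, with $s=2d/\delta$,
$$e^{-\delta}\nu^{1-\eta}>\mu',\qquad 2^de^{-s\delta}(\mathbf EW^{-s})^\eta<1.$$
Put $h=\lceil\eta k\rceil$ and $i=k-h$. The following hold with probability tending to $1$ as $k\to\infty$, uniformly in $n$.

1. All $R\in\mathcal Q_k$ within distance $2$ of $S$ satisfy $\rho_{i,k}(R)\ge e^{-\delta k}$. This follows from Markov's inequality and a union bound.
2. All $Q\in\mathcal Q_i$ in $N(S)$ satisfy $\chi_{n+k}(Q)\ge ce_ne^{-\delta k}$. This follows from the first item and Lemma 4.1, rescaled to each $Q$.
3. Every $i$-path in $N(S)$ of diameter at least $1/8$ has length at least $\nu^i$. Indeed, such a path uses a level-$1$ cube $Q$, the variable $\chi_i(Q)$ is a copy of $\chi_{i-1}$, and $\nu<\lambda$.

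On these events, the path realizing $\chi_{n+k}$ uses a chain of level-$i$ cubes of diameter at least $1/8$ with
$$\sum2^{-i}\rho_i(Q)\le Ce^{\delta k}\chi_{n+k}/e_n.$$
This chain carries an $i$-path of diameter at least $1/8$ whose length is at most $\sqrt d$ times the sum. Hence $\chi_{n+k}\ge ce_ne^{-\delta k}\nu^i\ge(\mu')^ke_n$ for large $k$. ∎

## 5. Upper bounds on diameter and variance

### 5.1. Diameter

**Lemma 5.1.** *If $n$ is $L$-regular and $j\le n$, then $\|M_{n,j}\|_p\le L\kappa^{j/p}a_n$. The variables $(H_n/a_n)^p$, for $L$-regular $n$, are uniformly integrable.*

*Proof.* Bounding the maximum by a sum,
$$\mathbf EM_{n,j}^p\le2^{dj}2^{-jp}(\mathbf EW^p)^ja_{n-j}^p=\kappa^j(\mu^ja_{n-j})^p.$$
This gives the first claim.

Let $M'$ be the second largest of the values $\Delta_n(Q)$ that define $M_{n,j}$. Then $H_n\le M_{n,j}+2^{dj}M'$. The weights below distinct cubes are independent, so
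$$\mathbf E(M')^{2p}\le\sum_{Q\ne Q'}\mathbf E[\Delta_n(Q)^p\Delta_n(Q')^p]\le C_ja_{n-j}^{2p}\le C_{j,L}a_n^{2p}.$$
Thus $H_n/a_n$ is at most a variable of $L^p$ norm $L\kappa^{j/p}$ plus a variable bounded in $L^{2p}$. Since $j$ is arbitrary, the second claim follows. ∎

### 5.2. Variance

Let $U$ be a finite connected union of level-$\ell$ cubes, and fix two nonempty compact subsets of $U$. Let $Z_n$ be the least length of an $n$-path in $U$ that joins them. For $L$-regular $n\ge\ell$ we have $\|Z_n\|_p\le C_{L,U}a_n$.

**Proposition 5.2.** *If $n$ is $L$-regular and $\ell\le k\le n$, then*
$$\mathbf E\operatorname{Var}(Z_n\mid\mathcal F_k)\le C_{L,U}\,\kappa^{k/p}a_n^2.$$

*Proof.* Let $\pi$ be the optimal path. Replacing $W_Q$ by an independent copy $\widehat W$ increases $Z_n$ by at most $\widehat W\psi_n(\pi;Q)/W_Q$. The Efron–Stein inequality [15] bounds the variance by the sum of the mean squares of these increases. Applying it conditionally on $\mathcal F_k$, and then using (2.1), we get
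$$\mathbf E\operatorname{Var}(Z_n\mid\mathcal F_k)\le C\sum_{j=k+1}^n\mathbf E\sum_{Q\in\mathcal Q_j}\frac{\psi_n(\pi;Q)^2}{W_Q^2}\le C\sum_{j=k+1}^n\mathbf E\Big[Z_n\max_{Q\in\mathcal Q_j,\,Q\subset U}\frac{\Delta_n(Q)}{W_Q^2}\Big].$$
The computation in Lemma 5.1, with one factor $\mathbf EW^p$ replaced by $\mathbf EW^{-p}$, bounds the $L^p$ norm of the maximum by $C_{L,U}\kappa^{j/p}a_n$. Since $p>2$, Cauchy–Schwarz finishes the proof. ∎

**Corollary 5.3.** *Let $n\to\infty$ along $L$-regular scales.*

1. *A subsequence of $Z_n/a_n$ converges in $L^2$.*
2. *If $\delta_n\to0$ and $\inf_n\mathbf P(Z_n\le\delta_na_n)>0$, then $Z_n/a_n\to0$ in probability.*

*Proof.* The variable $\mathbf E[Z_n\mid\mathcal F_k]/a_n$ is a function of a fixed finite set of weights. Multiplying each of them by a factor in $[1/t,t]$ changes this function by a factor in $[t^{-k},t^k]$. Its $L^p$ norm is bounded. By Arzelà–Ascoli and a diagonal argument, it converges in $L^2$ along a subsequence, for every $k$. Proposition 5.2 now gives the first claim.

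For the second, consider any subsequence along which $Z_n/a_n$ converges almost surely, say to $Z$. Then $\mathbf P(Z=0)>0$. The event $\{Z_n/a_n\to0\}$ is unaffected by changing finitely many weights. By Kolmogorov's zero–one law, $Z=0$ almost surely. ∎

## 6. An RSW-type result

### 6.1. Comparing crossings and diameters

**Proposition 6.1.** *For each $L$, the ratio $e_n/a_n$ is bounded below over the $L$-regular scales.*

*Proof.* Suppose that $e_n/a_n\to0$ along $L$-regular scales. By uniform integrability, $\mathbf P(H_n\ge c_0a_n)\ge c_0$ for some $c_0>0$. Fix integers $\ell>i\ge6$, to be chosen below. For $R\in\mathcal Q_\ell$, let $U(R)$ be the union of the level-$\ell$ cubes within distance $2^{1-i}$ of $R$. Call a pair $(R,R')$ *free* if the distance from $R$ to $R'$ by $n$-paths in $U(R)$ is $o(a_n)$ in probability.

With probability at least $\varepsilon_0$, the path realizing $\chi_n$ has length at most $e_n$. Follow it from a point of $S$ until it has first moved a distance $2^{-i}$. There are finitely many possibilities for the level-$\ell$ cubes containing the two ends. After passing to a subsequence, Corollary 5.3 therefore gives a deterministic free pair $(R,R+v)$ with $2^{-i-1}\le|v|_\infty\le2^{1-i}$.

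Freeness is unchanged if we use the density $\rho_{\ell,n}$ in place of $\rho_n$. The law of $\rho_{\ell,n}$ is invariant under all isometries of $2^{-\ell}\mathbf Z^d$. Hence $(R,R+gv)$ is free for every $R\in\mathcal Q_\ell$ and every signed permutation $g$. Two such steps produce a displacement $\pm2|v|_\infty$ along any chosen axis.

Consider the cubes $R+2|v|_\infty z$, $z\in\mathbf Z^d$, that lie in $S$ at distance at least $2^{3-i}$ from $\partial S$. Any two are joined by at most $C2^i$ free steps inside $S$. Consecutive steps can be glued at cost $M_{n,\ell}$. Every point of $S$ is joined to one of these cubes by a chain of at most $C$ level-$i$ cubes. Therefore
$$H_n\le o(a_n)+C2^iM_{n,\ell}+CM_{n,i}$$
in probability. By Lemma 5.1, choosing $i$ and then $\ell$ large contradicts the definition of $c_0$. ∎

*Proof of Theorem 3.1.* Fix $\mu'\in(\mu,\lambda)$. If $n$ is $1$-regular, Propositions 4.2 and 6.1 give
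$$a_{n+k}\ge\tfrac12e_{n+k}\ge c(\mu')^ka_n>\mu^ka_n$$
for a large $k$ that does not depend on $n$. So another $1$-regular scale lies in $(n,n+k]$. Since $0$ is $1$-regular, every scale is followed within $k$ steps by a $1$-regular one. Together with $a_{n+1}\le Ca_n$, this shows that all scales are $L$-regular for a single $L$. Proposition 6.1 then gives $e_n\ge ca_n$ for all $n$.

For $h\le n$, Lemma 4.1 and Markov's inequality now yield
$$\mathbf P(\chi_n<ta_n)\le C2^{dh}e^{-c2^h}+C_s^{h+1}t^s.$$
The same bound holds for $h>n$, because $\chi_n\ge\frac14\min\rho_n$, the minimum being over $N(S)$. For small $t$ take $h=\lceil2\log_2\log(1/t)\rceil$. Since $s$ is arbitrary, all moments of $a_n/\chi_n$ are bounded. ∎

In particular $\chi_n/a_n$ is tight in $(0,\infty)$, so
$$\lambda=\liminf_na_n^{1/n}.\tag{6.1}$$

### 6.2. Subsequential limits

From now on a bar denotes division by $a_n$, as in $\bar D_n$, $\bar\psi_n$ and $\bar\Delta_n$. For $Q\in\mathcal Q_j$ put
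$$m(Q)=2^{-j}\rho_j(Q)\frac{a_{n-j}}{a_n},\qquad A(Q)=\frac{\bar\Delta_n(Q)}{m(Q)},\qquad B(Q)=\frac{a_{n-j}}{\chi_n(Q)}.$$
We have $\|m(Q)\|_p\le C\kappa^{j/p}$, $\|A(Q)\|_p=1$, and $\|B(Q)\|_s\le C_s$ for all $s$. A path $\pi$ uses $Q$ exactly when
$$m(Q)\le2^dB(Q)\,\bar\psi_n(\pi;Q).\tag{6.2}$$

**Corollary 6.2.** *Every subsequence of $(\bar D_n)$ has a further subsequence along which $\sup|\bar D_n-D|\to0$ in $L^p$. Each such limit point $D$ is a geodesic metric, is bi-Hölder equivalent to the Euclidean metric, and satisfies $\|\max D\|_p=1$.*

*Proof.* Corollary 5.3 gives subsequential convergence at all pairs of dyadic points. Lemma 5.1 upgrades it to the stated convergence, and gives
$$\big\|\max\{\bar D_n(x,y):|x-y|_\infty<2^{-j}\}\big\|_p\le C\kappa^{j/p}.$$
By Lemma 2.1, (6.2) and Theorem 3.1,
$$\mathbf E\max\{1/\bar D_n(x,y):|x-y|_\infty\ge2^{-j}\}\le2^d\sum_{Q\in\mathcal Q_j,\,Q\subset S}\mathbf E\frac{B(Q)}{m(Q)}\le C^{j+1}.$$
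Both bounds pass to $D$, and Borel–Cantelli gives the two Hölder estimates. Midpoints pass to the limit by compactness, so $D$ is geodesic. ∎

## 7. The environment along a geodesic

Theorem 1.1 is trivial for constant $W$, so we assume that $W$ is not constant.

### 7.1. Lowering weights

We use one result from geometric measure theory [6]. Almost surely, the limit set of dyadic fractal percolation in $\mathbf R^d$, with any retention probability less than $1$, meets every Lipschitz curve in a set of zero $\mathcal H^1$-measure.

**Lemma 7.1.** *We have $\operatorname{ess\,inf}W<\lambda$.*

*Proof.* Clearly $\operatorname{ess\,inf}W\le\lambda$. Suppose that equality holds, and rescale $W$ so that both sides equal $1$.

Fix $i\ge2$ and a large $h$. By (6.1) there is $n\ge i+h$ with $a_n\le2a_{n-i-h}$. Since $W\ge1$, Lemma 4.1 shows that, with probability at least $3/4$, all $Q\in\mathcal Q_i$ in $S$ satisfy $\chi_n(Q)\ge ca_n$. Here $c$ does not depend on $i$. Also $D_n(\mathbf 0,\mathbf 1)\le4a_n$ with probability at least $3/4$. By Lemma 2.1, with probability at least $1/2$ there is an $i$-path in $S$ of diameter at least $1/2$ and length at most $C$.

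With probability at least $1/2$ this happens for infinitely many $i$. These paths have bounded Euclidean length, so a subsequence converges to a nonconstant Lipschitz curve $\gamma$. Let $\rho_i^-(x)$ be the minimum of $\rho_i$ over the level-$i$ cubes containing $x$. This function is lower semicontinuous in $x$ and nondecreasing in $i$. Hence $\int_\gamma\sup_i\rho_i^-\,d\mathcal H^1\le C$.

By König's lemma, $\mathcal H^1$-almost every point of $\gamma$ lies in a nested sequence of cubes whose weights have finite product. Choose $w>1$ with $\mathbf P(W<w)<1$. All but finitely many weights in such a sequence are less than $w$. So almost all of $\gamma$ lies in countably many fractal percolation sets with retention probability $\mathbf P(W<w)$. This contradicts [6]. ∎

Increasing $\mu$ does not change $a_n$ or invalidate the results above. We may therefore fix $w_0<\mu$ with $q=\mathbf P(W\le w_0)>0$. Let $(W_Q')$ be independent *auxiliary* variables with the law of $W$ conditioned on $W\le w_0$. To *lower* $R\in\mathcal Q_j$ by $h$ levels means to replace $W_Q$ by $W_Q\wedge W_Q'$ for all $Q\subset R$ of levels $j+1,\dots,j+h$.

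The law of $W_Q\wedge W'_Q$ is at most $1+1/q$ times that of $W_Q$. Hence, if a deterministic set of $N$ weights is lowered and $\varphi\ge0$, then
$$\mathbf E\varphi(\text{lowered weights})\le(1+1/q)^N\,\mathbf E\varphi(\text{weights}).\tag{7.1}$$

**Lemma 7.2.** *For $\zeta,\varepsilon>0$ there are $h\ge1$ and $\tau>0$ with the following property. For $R\in\mathcal Q_j$ and $n\ge j+h$, with probability at least $1-\varepsilon$, lowering $R$ by $h$ levels multiplies $\rho_n$ by factors in $[\tau,1]$ and makes $\bar\Delta_n(R)\le\zeta m(R)$.*

We call $R$ *soft* when this event occurs. It depends only on the weights and auxiliary variables below $R$.

*Proof.* By scaling, take $R=S$. Let $i\le h$. Each point of $S$ is within $D_n$-distance $M_{n,i}$ of a point of $2^{-i}\mathbf Z^d$. Join each pair of these grid points by a fixed chain of at most $C2^h$ level-$h$ cubes. After lowering, $\rho_h\le w_0^h$ on $S$. The mean of the lowered diameter is therefore at most
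$$2\mathbf EM_{n,i}+C4^{di}w_0^ha_{n-h}\le Ca_n\big(\kappa^{i/p}+4^{di}(w_0/\mu)^h\big).$$
Choose $i$ large, then $h$ large, and then $\tau$ small. ∎

### 7.2. Rare environments carry little length

Fix $x,y\in S$ and an event $E\in\mathcal F_k$. Let $\pi$ be the $D_n$-geodesic from $x$ to $y$, and put $X=\mathbf E[\mathbf 1_E\bar D_n(x,y)]$. The constants below do not depend on $x,y,k,E$. Sums over $Q$ run over the level-$j$ cubes in $S$.

**Proposition 7.3.** *There is $h_0$ such that the following holds for $j\ge2k$ and $n\ge j+h_0$. For each $Q$, let $Y_Q\ge0$ be a function of the weights and auxiliary variables below the cubes of $N(Q)$. Then*
$$\sum_Q\mathbf E[\mathbf 1_E\,\bar\psi_n(\pi;Q)\,Y_Q]\le C\max_Q\|Y_Q\|_4\,(X+\kappa^{j/p}).$$

*Proof.* We may assume $\|Y_Q\|_4\le1$.

*Step 1: concentric regions.* Fix $Q$. For $1\le r\le j/8$ put $i=j-4r$, and call the cubes of level $i+4$ *small*. The cube $Q^{i+1}$ contains exactly one point $z$ of $2^{-i}\mathbf Z^d$. Let $V_r$ be the union of the level-$i$ cubes containing $z$, and let $U_r=N(Q^{i+4})$. Then $U_1=N(Q)$ and $V_{r-1}\subset U_r\subset V_r$. The distance from $Q^{i+4}$ to $\partial V_r$ is at least $8$ small sides. The *ring* consists of the small cubes whose centers are exactly $4$ small sides from the center of $Q^{i+4}$.

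Call a weight or auxiliary variable *inner* if it is below a small cube of $U_r$. Let $G_r$ be the event that:

- all weights of levels $i+1,\dots,i+4$ in $V_r$ lie in $[1/K,K]$;
- every cube $R$ of the ring has $B(R)\le K$;
- every small cube $R$ of $V_r$ that is not in $U_r$ is soft and has $A(R)\le K$.

The event $G_r$ involves no inner variables, while $Y_Q,G_1,\dots,G_{r-1}$ involve only inner variables. In particular the $G_r$ are independent. On $G_r$, Theorem 3.1 shows that $m(R)/m(R^i)$ lies between positive constants depending on $K$, for each small cube $R\subset V_r$.

Put $\varepsilon=2^{-36d}$. We choose $K$ large, then the parameter $\zeta$ of Lemma 7.2 as in Step 3, and then $h=h_0$ and $\tau$. We can arrange that $\mathbf P(G_r^c)\le\varepsilon$, and that with probability at least $1/2$ all small cubes of $U_r$ are soft.

*Step 2: making the center free.* Suppose that $x,y\notin V_r$. Write $Z=\bar D_n(x,y)$. Let $Z^0$ be the corresponding distance when segments labelled in $U_r$ cost nothing. Choose an optimal path $\pi^0$ without reference to the inner variables. Clearly
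$$\bar\psi_n(\pi;U_r)\le Z-Z^0.$$

If $\pi^0$ avoids $U_r$, then $Z=Z^0$, and we put $m^0=0$. Otherwise, consider the part of $\pi^0$ before its first visit to $U_r$ and the part after its last visit. Each contains a piece in the interior of the ring whose diameter is a quarter of a small side. As in Lemma 2.1, the two parts use ring cubes $R'$ and $R''$, respectively. Let $T',T''\subset S$ be their level-$i$ ancestors, and put $m^0=m(T')+m(T'')$. Then $m^0$ does not depend on the inner variables.

Delete the portion of $\pi^0$ that runs from its first segment in $R'$ through its last segment in $R''$. On $G_r$ this removes length at least $c_Km^0$, by (6.2). Reconnect the two ends through $T'$ and $T''$, which share the point $z$. This gives
$$Z\le Z^0-c_Km^0+\bar\Delta_n(T')+\bar\Delta_n(T'').\tag{7.2}$$
Let $A^{\rm in}$ be the sum of $A(R)$ over the small cubes of $U_r$. Bounding each diameter in (7.2) by a sum over small cubes, we obtain
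$$\bar\psi_n(\pi;Q)\le C_Km^0(1+A^{\rm in})\qquad\text{on }G_r.\tag{7.3}$$

*Step 3: bounding $m^0$.* Suppose that $G_r$ occurs, that $m^0>0$, and that the small cubes of $U_r$ are soft. Lower all small cubes of $V_r$, and mark the resulting quantities with a star. The construction giving (7.2) now gives
$$Z^*\le Z^0-c_Km^0+\zeta C_Km^0\le Z-\tfrac12c_Km^0,$$
if $\zeta$ is small in terms of $K$. In the original weights, the geodesic $\pi^*$ has length at least $Z$ and at most $Z^*+\tau^{-1}\bar\psi_n^*(\pi^*;V_r)$. Hence $\bar\psi_n^*(\pi^*;V_r)\ge\frac12\tau c_Km^0$.

Softness of the small cubes of $U_r$ is independent of $\mathbf 1_{E\cap G_r}m^0$. Also, $i\ge k$, so lowering does not affect $E$. By (7.1),
$$\mathbf E[\mathbf 1_{E\cap G_r}m^0]\le C\,\mathbf E[\mathbf 1_E\,\bar\psi_n(\pi;V_r)].\tag{7.4}$$

*Step 4: summation.* Let $r_Q$ be the first $r$ for which $r>j/8$ or $V_r$ contains $x$ or $y$. Let $r<r_Q$. By (7.3), independence, Hölder's inequality and (7.4), the event that $G_r$ is the first good event contributes at most
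$$C\,\mathbf E[\mathbf 1_{E\cap G_r}m^0]\,\|Y_Q\|_4\|1+A^{\rm in}\|_2\,\varepsilon^{(r-1)/4}\le C2^{-9dr}\,\mathbf E[\mathbf 1_E\,\bar\psi_n(\pi;V_r)]$$
to the term indexed by $Q$. A given level-$i$ cube lies in $V_r$ for at most $3^d2^{4dr}$ choices of $Q$. Summing over $Q$ and $r$ gives at most $CX$.

On the remaining event, $G_r$ fails for all $r<r_Q$. By (2.1), Lemma 5.1 and Hölder's inequality, it contributes at most $C\kappa^{j/p}2^{-9dr_Q}$. At most $C2^{8dr}$ cubes have $r_Q=r$, so these terms sum to at most $C\kappa^{j/p}$. ∎

### 7.3. Comparison up to constants

Let $\Gamma_j$ be the minimum of $\sum2^{-j}\rho_j(Q)$ over chains of level-$j$ cubes in $S$ whose first cube contains $x$ and whose last cube contains $y$. Let $\mathcal U$ be the set of level-$j$ cubes used by $\pi$. Suppose that $j\ge2k$, $2^{-j}\le|x-y|_\infty$ and $n\ge j+h_0$. Then
$$X\le\frac{a_{n-j}}{a_n}\mathbf E[\mathbf 1_E\Gamma_j]\le\mathbf E\Big[\mathbf 1_E\sum_{Q\in\mathcal U}m(Q)\Big]+C\kappa^{j/p}\le C(X+\kappa^{j/p}).\tag{7.5}$$
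For the first inequality, follow the optimal chain, which is $\mathcal F_j$-measurable. The second is Lemma 2.1, with the two end cubes added. The third is (6.2) and Proposition 7.3 with $Y_Q=B(Q)$.

**Corollary 7.4.** *We have $c\lambda^n\le a_n\le C\lambda^n$.**Proof.* Take $x=\mathbf 0$, $y=\mathbf 1$, $k=0$ and $E$ the whole space. Since $\chi_n\le D_n(\mathbf 0,\mathbf 1)\le H_n$, we have $c\le X\le1$. So (7.5) gives $\mathbf E\Gamma_j\asymp a_n/a_{n-j}$. The choice $n=j+h_0$ shows that $\mathbf E\Gamma_j\asymp a_j$. Hence $a_n\asymp a_ja_{n-j}$, where the case $n-j<h_0$ follows from Theorem 3.1. Apply Fekete's lemma in both directions, and identify the rate by (6.1). ∎

**Corollary 7.5.** *Any two limit points $D,\widetilde D$ of $(\bar D_n)$ satisfy $\widetilde D\le CD$ almost surely.*

*Proof.* Fix $x\ne y$. By (7.5) and Corollary 7.4, for large $j$,
$$\mathbf E[\mathbf 1_E\widetilde D(x,y)]\le C\lambda^{-j}\mathbf E[\mathbf 1_E\Gamma_j]\le C\big(\mathbf E[\mathbf 1_ED(x,y)]+\kappa^{j/p}\big).$$
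Let $j\to\infty$. The resulting inequality holds for all $E\in\bigcup_k\mathcal F_k$, and both limits are functions of the weights. So $\widetilde D(x,y)\le CD(x,y)$ almost surely. Continuity gives the bound for all $x,y$ simultaneously. ∎

## 8. The limit of the cascade metrics

### 8.1. Forcing a geodesic through a gap

We compare two depths $n$ and $\tilde n$ on the same weights. Fix $\theta,\beta>0$. A subpath of the $D_n$-geodesic is a *gain in $Q$* if it lies in the interior of $Q$ and its endpoints $u,v$ satisfy
$$\bar D_{\tilde n}(u,v)\le(\theta+\beta)\bar D_n(u,v).$$
Let $\Lambda_Q$ be the supremum of the $\bar\psi_n$-lengths of gains in $Q$, or $0$ if there is none.

**Proposition 8.1.** *There are $c_1>0$ and $h_1$, depending on $\beta$, with the following property. Let $j\ge0$ and $n,\tilde n\ge j+h_1$. Then for at least one of the triples $(n,\tilde n,\theta)$ and $(\tilde n,n,1/\theta)$,*
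$$\mathbf E\Big[\mathbf 1_E\sum_Q\Lambda_Q\Big]\ge c_1(X-C\kappa^{j/p})$$
*for all $x,y\in S$ with $|x-y|_\infty\ge2^{-j}$ and all $E\in\mathcal F_k$ with $2k\le j$.*

*Proof.* We will choose constants $b_0\ll b_1\ll b_2$. Write $s_i=2^{-j-b_i}$.

*Step 1: the test.* Let $R$ be a dyadic cube of side $s_1$, and let $e$ be a coordinate direction. Take the subcubes of side $s_2$ that meet the axis of $R$ in direction $e$, and remove the $2^d$ that contain the center. Two rods remain, separated by a gap of length $2s_2$. Let $g_n(R,e)$ be the least $\bar\psi_n$-length of a path in $R$ joining the rods.

The ratio $g_{\tilde n}(R,e)/g_n(R,e)$ depends only on the weights below $R$. Its law is the same for all $R$ and $e$. After exchanging the two triples if necessary, it is at most $\theta$ with probability at least $1/2$. When this event occurs, call $R$ *favorable for $e$*.

*Step 2: good cubes.* Let $L_0$ be the least integer with $d(2/3)^{L_0}<2^{-b_0}/4$. For $Q\in\mathcal Q_j$ write $m=m(Q)$. Call $Q$ *good* if the following hold, where $\eta_1=\frac13\min(\eta,\sigma/(2L_0))$.

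- (a) $B(Q)\le2^{-d-1}/\sigma$.
- (b) Each subcube of side $s_0$ has $\bar\Delta_n\le2^{-d-1}\sigma m$.
- (c) In each direction $e$, each row of $\lfloor2^{b_1-b_0}/(24d)\rfloor$ consecutive subcubes of side $s_1$ contains one that is favorable for $e$.
- (d) Each $n$-path in $Q$ of diameter at least $s_1/8$ has $\bar\psi_n>\eta m$.
- (e) Each subcube of side $s_2$ has $\bar\Delta_n\le2^{-d}\eta_1m$.
- (f) Each $n$-path in $Q$ of diameter at least $s_2$ has $\bar\psi_n\ge\eta_2m$.
- (g) After the subcubes of side $s_2$ are lowered by $h$ levels, their values of $\bar\Delta_n$ sum to at most $\min(\eta_1,\beta\eta_2)m$, and so do their values of $\bar\Delta_{\tilde n}$.

Choose $\sigma,b_0,b_1,\eta,b_2,\eta_2,h$ in this order, with $b_1\ge b_0+2$ and $b_2\ge b_1+5$. Each condition can be given arbitrarily small failure probability, uniformly in $j,n,\tilde n$.

For (a), (d) and (f), use Theorem 3.1 and Lemma 2.1. For (b) and (e), use Lemma 5.1. For (c), use independence and a union bound. For (g), use the proof of Lemma 7.2, which works for all large $h$ and all depths, together with Corollary 7.4, which compares the two normalizations. The parameters do not depend on which triple was selected in Step 1. Put $h_1=b_2+h+h_0$.

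Apply (6.2) and Proposition 7.3 with $Y_Q=B(Q)\mathbf 1\{Q\text{ is not good}\}$, whose $L^4$ norm we can make as small as we wish. Subtracting the result from (7.5) gives
$$\mathbf E\Big[\mathbf 1_E\sum_{Q\in\mathcal U,\ Q\text{ good}}m(Q)\Big]\ge\tfrac12X-C\kappa^{j/p}.\tag{8.1}$$

We claim that if $Q\in\mathcal U$ is good, then lowering a suitable set of its subcubes of side $s_2$ makes $\Lambda_Q\ge\eta_2m$. The number of possible sets is bounded, and lowering affects neither $E$ nor $m(Q)$. So the claim, (7.1) and (8.1) prove the proposition.

*Step 3: a tube with an essential gap.* For a union of cubes $T$, let $F(T)$ be the $\bar D_n$-distance from $x$ to $y$ when $T$ costs nothing. Rerouting inside a cube $R$ gives
$$F(T\cup R)\le F(T)\le F(T\cup R)+\bar\Delta_n(R).\tag{8.2}$$

By (a) and (6.2), $\bar\psi_n(\pi;Q)\ge2\sigma m$. Consider the subcubes of side $s_0$ containing the start of the first segment of $\pi$ in $Q$ and the end of the last one. In each, choose a cube of side $s_1$ containing its center. Join the centers of these two cubes by a polygonal line $\gamma$ with at most one straight piece in each coordinate direction. It passes through centers of cubes of side $s_1$, all at distance at least $s_1$ from $\partial Q$.

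For a subarc $J$ of $\gamma$, let $T(J)$ be the union of the cubes of side $s_2$ that meet $J$. Its *saving* is
$$f(J)=F(\emptyset)-F(T(J)).$$
By (b), $f(\gamma)\ge\sigma m$. If $J$ has Euclidean length less than $s_0/4$, then $T(J)$ is covered by $2^d$ subcubes of side $s_0$. In that case (b) and (8.2) give $f(J)\le\sigma m/2$.

If $J$ is longer, its middle third contains a straight piece of length at least $s_0/(12d)$. By (c), this piece crosses a cube $R$ that is favorable for its direction $e$. Remove from $J$ the open segment of length $3s_2$ centered at the center $w$ of $R$. This leaves arcs $J',J''$, each at most $2/3$ as long as $J$. Inside $R$, the sets $T(J')$ and $T(J'')$ are exactly the two rods of Step 1. Their union is $T(J)$ with the $2^d$ cubes at $w$ removed.

Start from $\gamma$ and repeatedly pass to the piece with the larger saving. Within $L_0$ steps the saving falls from at least $\sigma m$ to at most $\sigma m/2$. So at some step,
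$$F(T(J))\le\min\{F(T(J')),F(T(J''))\}-\frac{\sigma m}{2L_0}.\tag{8.3}$$
Fix this step, together with its $R$, $e$ and $w$. Lower the cubes of $T^*=T(J')\cup T(J'')$, and again use a star for the new quantities.

*Step 4: the new geodesic crosses the gap.* By (8.2), (e), (g) and (8.3),
$$\bar D_n^*(x,y)\le F(T(J))+2\eta_1m<\min\{F(T(J')),F(T(J''))\}.$$
A path with no segment in $T(J'')$ has new length at least $F(T(J'))$, and symmetrically. So $\pi^*$ has segments in both sets. It therefore contains a subpath with endpoints $u\in T(J')$ and $v\in T(J'')$ and with no segment in $T^*$.

Let $t$ be the $\bar\psi_n$-length of this subpath, which is the same before and after lowering. Going along $T^*$ and across the gap, we see from (e) and (g) that
$$t=\bar D_n^*(u,v)\le2\eta_1m<\eta m.$$
The point $u$ is at distance at least $s_1$ from $\partial Q$. So by (d), the subpath has diameter less than $s_1/8$.

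The line $\gamma$ is monotone in every coordinate. Hence $w$ lies coordinatewise between any point of $J'$ and any point of $J''$. It follows that the subpath stays within distance $s_1/4+3s_2<s_1/2$ of $w$. Thus it lies in the interior of $R$ and joins the two rods. This gives $t\ge g_n(R,e)$, and (f) gives $t\ge\eta_2m$.

Finally, join $u$ to $v$ along $T^*$ and the path realizing $g_{\tilde n}(R,e)$. Since $R$ is favorable, (g) yields
$$\bar D_{\tilde n}^*(u,v)\le g_{\tilde n}(R,e)+\beta\eta_2m\le(\theta+\beta)t.$$
The subpath is thus a gain in $Q$ of length at least $\eta_2m$, as claimed. ∎

### 8.2. Uniqueness of the limit

*Proof of Theorem 1.1.* Let $D$ and $\widetilde D$ be limits of $(\bar D_n)$ along sequences $n_l$ and $\tilde n_l$. By Corollary 7.5 there are optimal deterministic constants $0<c_*\le C_*<\infty$ with $c_*D\le\widetilde D\le C_*D$ almost surely.

Suppose that $c_*<C_*$. Put $\theta=\sqrt{c_*C_*}$, and choose $\beta>0$ with
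$$\theta+2\beta\le C_*,\qquad 1/\theta+2\beta\le1/c_*.$$
These conditions are symmetric under exchanging $D$ and $\widetilde D$. We may therefore assume that, for infinitely many $j$, Proposition 8.1 holds for $(n_l,\tilde n_l,\theta)$ for infinitely many $l$.

Fix such $j$ and $l$, and write $n=n_l$ and $\tilde n=\tilde n_l$. Put
$$\epsilon_l=\sup(\bar D_{\tilde n}-C_*\bar D_n)_+,$$
which tends to $0$ in $L^1$. Gains in different cubes are disjoint subpaths of the geodesic. Choosing one in each cube leaves at most $2^{dj}+1$ other subpaths. By the triangle inequality,
$$\bar D_{\tilde n}(x,y)\le C_*\bar D_n(x,y)-\beta\sum_Q\Lambda_Q+(2^{dj}+1)\epsilon_l.$$
Multiply by $\mathbf 1_E$, take expectations, and apply Proposition 8.1. Letting $l\to\infty$ and then $j\to\infty$, we obtain
$$\mathbf E[\mathbf 1_E\widetilde D(x,y)]\le(C_*-\beta c_1)\,\mathbf E[\mathbf 1_ED(x,y)]$$
for all $x\ne y$ and all $E\in\bigcup_k\mathcal F_k$. As in Corollary 7.5, it follows that $\widetilde D\le(C_*-\beta c_1)D$ almost surely. This contradicts the optimality of $C_*$.

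Hence $\widetilde D$ is a deterministic multiple of $D$. Both diameters have $L^p$ norm $1$, so $\widetilde D=D$. By Corollary 6.2, the whole sequence $\bar D_n$ converges to $D$, which has the stated geometric properties. Finally, $\mathbf E\bar D_n(\mathbf 0,\mathbf 1)\to\mathbf ED(\mathbf 0,\mathbf 1)\in(0,\infty)$, and Corollary 7.4 gives the order of the normalization. ∎

### 8.3. The supercritical phase

*Proof of Proposition 1.2.* Suppose that $D_n/c_n$ converges in law to a metric. Choose $\nu$ with $\lambda<\nu<w_*/2$. Along a subsequence, $\mathbf P(\chi_{n-2}<\nu^{n-2})$ is bounded below.

For $Q=[1/4,1/2]^d$ we have $N(Q)\subset S$, and $\chi_n(Q)$ is a copy of $\chi_{n-2}$. So, with probability bounded below, two points of $S$ at distance $1/16$ have $D_n$-distance at most $C\nu^n$. The limit is continuous and positive off the diagonal. Hence $c_n\le C'\nu^n$ along this subsequence.

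On the other hand, the center of a level-$n$ cube $R$ is at $D_n$-distance at least $2^{-n-1}\rho_n(R)$ from its corners. By the law of large numbers for the maximum of a branching random walk [5], $(\max_{R\subset S}\rho_n(R))^{1/n}\to w_*$ almost surely. Thus $H_n/c_n\to\infty$ along the subsequence, which contradicts convergence. ∎
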